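\documentclass[reqno,11pt]{amsart}
\usepackage{geometry,amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\I}{\mathcal I}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Absence of ballistic transport]{Kotani theory, one-site scattering, and absence of ballistic transport in the Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

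\begin{abstract}
We prove that the Anderson model on $\Z^d$ is never ballistic: in every dimension, for every non-degenerate single-site law, and at every disorder, the mean square displacement is $o(t^2)$. For bounded laws, Bernoulli included, we gain a power of $\log t$. For a class of everywhere positive densities, including the Gaussian and Cauchy ones, we gain a power of $t$. The proof resembles the partial Kotani theory of Ge, Jitomirskaya and You, in a setting without cocycles. Two ingredients hold for arbitrary stationary potentials: a quantitative partial reflectionlessness, and the fact that only absolutely continuous states can be ballistic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An electron in a perfect crystal travels a distance proportional to time \cite{ak}. Impurities are expected to put an end to this, however weak they are. The standard setting for the question is the Anderson model \cite{anderson},
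\begin{equation}\label{H}
(Hu)(x)=\sum_{|y-x|=1}u(y)+V(x)u(x),\qquad x\in\Z^d,
\end{equation}
where the $V(x)$ are independent, identically distributed real random variables. Transport is measured by the mean square displacement
\[
M(t)=\E\sum_{x\in\Z^d}|x|^2\,|\langle\delta_x,e^{-itH}\delta_0\rangle|^2 .
\]
One always has $M(t)\le 2dt^2$, with equality for constant $V$. For random $V$ the prediction is $M(t)=O(t)$, and linear growth at weak disorder in $d\ge3$ is Problem 3 on Simon's list \cite{sim00}. Before that comes a more basic problem: \emph{is the motion slower than ballistic at all?}

The answer is known where the model is localized, for instance in dimension one \cite{ckm} and at large disorder for regular laws \cite{fs,am}. Indeed, pure point spectrum excludes ballistic motion \cite{sim90}. At weak disorder $\lambda V$, diffusion was derived up to times given by a negative power of $\lambda$, by Erd\H os, Salmhofer and Yau \cite{esy} and later by Black, Drogin and Hern\'andez \cite{bdh}. These results do not concern the limit $t\to\infty$ at fixed $\lambda$. Diffusion for all times is known for potentials that fluctuate in time \cite{kang}. On the other hand, randomness alone is not enough: on regular trees the weakly disordered model \emph{is} ballistic \cite{klein,aw}. We know of no earlier bound $M(t)=o(t^2)$ that covers the regime where extended states are expected on $\Z^d$.

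Here we solve this problem, with no assumption on the dimension, the disorder or the spectral type.

\begin{Theorem}\label{main1}
Let $d\ge1$, and let the $V(x)$ be i.i.d.\ with a law that is not a point mass. Then
\[
\lim_{t\to\infty}M(t)/t^2=0.
\]
If the law has bounded support, then $M(t)\le Ct^2(\log t)^{-1/100}$ for $t\ge2$.
\end{Theorem}

For a class of laws containing every Gaussian and every Cauchy distribution, the transport exponent itself drops.

\begin{Theorem}\label{main2}
Let $d\ge1$, and let the $V(x)$ be i.i.d.\ with a density $\rho$ such that
\begin{equation}\label{rho}
\sup_{v\in\R}(1+v^2)\rho(v)<\infty,\qquad \inf_{|v|\le R}\rho(v)>0\ \text{ for every }R.
\end{equation}
Then there are $c,C>0$ such that
\[
M(t)\le Ct^{2-c},\qquad t\ge1.
\]
Moreover, for some $c'>0$, almost surely $\sum_x|x|^2|\langle\delta_x,e^{-itH}\delta_0\rangle|^2=O(t^{2-c'})$.
\end{Theorem}

\begin{Remark}
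Both sets of hypotheses are invariant under $V\mapsto\lambda V$, $\lambda\ne0$. The theorems therefore hold at arbitrarily weak disorder, with constants depending on $\lambda$.
\end{Remark}

\begin{Remark}
We do not reach the diffusive bound $O(t)$. For the uniform and Bernoulli laws our gain is only logarithmic.
\end{Remark}

Independence is not needed for the first assertion of Theorem \ref{main1}. A random field $V$ is \emph{stationary} if its law is invariant under the translations of $\Z^d$.

\begin{Definition}
A stationary field $V$ is \emph{locally nondeterministic} if, almost surely, the conditional law of $V(0)$ given $(V(x))_{x\ne0}$ is not a point mass.
\end{Definition}

\begin{Theorem}\label{main3}
If $V$ is stationary and locally nondeterministic, then $M(t)=o(t^2)$.
\end{Theorem}

This is a statement of Kotani type in arbitrary dimension. Classical Kotani theory \cite{kot,sim83} says that a one-dimensional ergodic operator is reflectionless almost everywhere on the set where its Lyapunov exponent vanishes. If that set has positive measure, the potential is deterministic. On a strip, Kotani and Simon \cite{ks} obtained determinism when \emph{all} the exponents vanish. Ge, Jitomirskaya and You \cite{gjy} showed that reflectionlessness can be established for the center of a partially hyperbolic cocycle alone, while the remaining exponents are positive. They combined this with a Wronskian argument in the two-dimensional center to prove Cantor spectrum. The center construction has since been extended to one-dimensional operators of infinite range \cite{gjy2,gj,lwyz}.

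As in \cite{gjy}, reflectionlessness is proved here only for the part of the system that propagates. On $\Z^d$ there is no cocycle, and we single out that part by a weight. Let $X$ be multiplication by $x_1$. For $z=E+i\eta$, $\eta>0$, put
\begin{equation}\label{defw}
G=(H-z)^{-1},\qquad g=\langle\delta_0,G\delta_0\rangle,\qquad w=\eta^3\|XG\delta_0\|^2 .
\end{equation}
The weight $w$ is the local density of states multiplied by a mean square velocity on the time scale $1/\eta$. For a function $F$ of $(E,V)$ and an event $\mathcal E$, write
\[
\I[F]=\int_\R\E F\,dE,\qquad \I[F;\mathcal E]=\I[F\mathbf 1_{\mathcal E}].
\]
Set
\begin{equation}\label{defm}
m(\eta)=\frac2\pi\,\I[w],\qquad b(\eta)=\eta\, m'(\eta).
\end{equation}
We will see that $m$ is bounded and nondecreasing, and that transport in the direction $x_1$ is ballistic exactly when $m(0+)>0$. Finally, let $\E_0$ be the conditional expectation given $(V(x))_{x\neq0}$, and put
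\begin{equation}\label{defk}
\kappa=1-\frac{|\E_0\,g^2|}{\E_0|g|^2}\in[0,1].
\end{equation}
The quantity $\kappa$ measures how much the randomness at one site spreads the phase of $g$. Our first general ingredient is the following.

\begin{Theorem}[Partial reflectionlessness]\label{refl}
There is an absolute constant $C$ such that, for every stationary $V$, every $\eta>0$ and every $\kappa_0\in(0,1]$,
\[
\I[w;\kappa\ge\kappa_0]\le C\,m(\eta)^{7/10}\big(b(\eta)/\kappa_0\big)^{3/10}.
\]
\end{Theorem}

Since $b(\eta)\to0$ as $\eta\to0$, ballistic weight can survive only where the site does not scatter.

The second ingredient is a bound of Landauer type (Proposition \ref{flux}), which prevents a sparse set of resonant sites from carrying the current. It is what allows singular laws in Theorem \ref{main1}. It also has a spectral consequence. Let $Q$ be the asymptotic velocity in the direction $x_1$, defined in Section \ref{secvel}.

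\begin{Theorem}\label{ac}
For every stationary potential on $\Z^d$, almost surely $Q$ vanishes on the singular subspace of $H$.
\end{Theorem}

\subsection{Further results and remarks}
Under the hypothesis of Theorem \ref{main3} we obtain $Q=0$. Equivalently, the current--current correlation measure $\nu$ of Section \ref{secvel} has no atom at zero frequency, so there is no Drude peak. See \cite{bes,km} for the role of this measure in the Kubo formula. Under \eqref{rho} the proof gives $\nu([-\eta,\eta])\le C\eta^c$.

Theorem \ref{ac} goes in the opposite direction to the Guarneri--Combes--Last bounds \cite{last}, which derive transport from continuity of spectral measures.

The rank-one identities we use go back to Aronszajn and Simon--Wolff \cite{sw}. Jak\v si\'c and Last \cite{jl1,jl2} used such identities to study cyclic subspaces and multiplicity for Anderson type operators in any dimension. The dynamical meaning of reflectionlessness in one dimension is the subject of \cite{brs}, and the relation between Landauer conductance and absolutely continuous spectrum in one dimension is that of \cite{bjlp}.

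We expect that the positivity assumption in Theorem \ref{main2} can be removed.

\medskip
\noindent\textbf{Conjecture.} For every i.i.d.\ potential whose law is not a point mass, $M(t)=O(t^{2-c})$ for some $c>0$.

\subsection{Structure of the paper}
Section \ref{strategy} is an informal outline, and Section \ref{pre} fixes the tools. Sections \ref{seckot} and \ref{secflux} contain the two general ingredients. They are combined in Section \ref{sec13} to give Theorems \ref{main3} and \ref{main1}. Theorem \ref{main2} is proved in Section \ref{sec2}, using a standard estimate at large energies that is recalled in the Appendix.

\section{The strategy}\label{strategy}

Nothing in this section is used in the proofs. The following dictionary records an analogy.

\begin{center}
\begin{tabular}{l|l}
\hline\hline
Finite-range operators on $\Z$ \cite{gjy} & Operators on $\Z^d$\\
\hline
center with zero exponent & weight $w$ that survives as $\eta\to0$\\
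hyperbolic directions & states that do not contribute to $w$\\
the center is reflectionless & past and future velocities agree: $b(\eta)\to0$\\
Wronskian argument in the center & self-adjointness of the displacement\\
\hline
\end{tabular}
\end{center}

Consider the vector $\mathbf y=G^*JG\delta_0$, where $J$ is the current. Its norm is the displacement, $w=\eta^3\|\mathbf y\|^2$. Because $H$ is real, its real part compares the motion forward in time with the motion backward in time. By stationarity, the mean square of that real part is controlled by $b$. Thus for a ballistic particle $\mathbf y$ is almost purely imaginary.

Now vary $V(0)$. We show that
\[
\mathbf y=i\,g\,\zeta+2ia\Re(G\delta_0),
\]
where neither the vector $\zeta$ nor the real number $a$ depends on $V(0)$. If the phase of $g$ is spread out, the first term cannot stay imaginary unless it is small. This leaves a single direction, $\Re(G\delta_0)$. Along it $\mathbf y$ is an imaginary function of $H$ applied to $\delta_0$. But $G^*JG$ is self-adjoint and almost commutes with $H$, so this component is small as well. This gives Theorem \ref{refl}.

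It remains to show that the weight does not escape to the event where $\kappa$ is small. For general laws the danger is $|g|\gg1$, and we exclude it by counting channels through a hyperplane. This gives $m\le Cb^{1/100}$ for bounded laws. For laws satisfying \eqref{rho} the danger is $|g|\ll1$, and we exclude it by resampling the neighbors of the origin. This gives $m\le C(b+\eta)$. As $b=\eta m'$, both bounds are differential inequalities, and they integrate to the stated rates.

\section{Preliminaries}\label{pre}

Throughout, $V$ is stationary. Inner products are linear in the second argument, $A(x,y)=\langle\delta_x,A\delta_y\rangle$, and $e=(1,0,\dots,0)$. Complex conjugates and real and imaginary parts of vectors are taken entrywise. It suffices to bound the contribution of $x_1^2$ to $M(t)$, since the other coordinates are treated identically.

\subsection{Covariant operators}
A measurable, uniformly bounded family $A=A(V)$ is \emph{covariant} if translating $V$ conjugates $A$ by the same translation. Bounded Borel functions of $H$ are covariant. By stationarity, $\tau(A)=\E A(0,0)$ is a trace on the von Neumann algebra of such families. The norm $\|A\|_2=\tau(A^*A)^{1/2}=(\E\|A\delta_0\|^2)^{1/2}$ satisfies
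\begin{equation}\label{hs}
\|A^*\|_2=\|A\|_2,\qquad \|A_1AA_2\|_2\le\|A_1\|\,\|A\|_2\,\|A_2\|.
\end{equation}

\subsection{Current and velocity}\label{secvel}
The current $J=i[H,X]$ has the nonzero entries $J(x,x\pm e)=\pm i$. It is self-adjoint and covariant, with $\|J\|\le2$ and $\|J\|_2^2=2$. Left and right multiplication by $H$ commute on $L^2(\tau)$. Let $\sigma$ be their joint spectral measure for the vector $J$ (cf.\ \cite{bes,km}). Then, for finite sums and bounded Borel functions,
\begin{equation}\label{sigma}
\Big\|\sum_jf_j(H)Jh_j(H)\Big\|_2^2=\iint\Big|\sum_jf_j(s)h_j(s')\Big|^2d\sigma(s,s').
\end{equation}
Let $\nu$ be the image of $\sigma$ under $(s,s')\mapsto\xi=s-s'$. Its total mass is $2$.

With $J(r)=e^{irH}Je^{-irH}$ we have
\begin{equation}\label{heis}
e^{itH}Xe^{-itH}\delta_0=\int_0^tJ(r)\delta_0\,dr,\qquad
\E\|Xe^{-itH}\delta_0\|^2=\int\frac{4\sin^2(\xi t/2)}{\xi^2}\,d\nu(\xi).
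\end{equation}
By the mean ergodic theorem, $t^{-1}\int_0^tJ(r)\,dr$ converges in $\|\cdot\|_2$ to a self-adjoint covariant operator $Q$, the \emph{asymptotic velocity}. It commutes with $H$, and $\|Q\|\le2$, $\|Q\|_2^2=\nu(\{0\})$. If a covariant $A$ commutes with $H$, then $\tau(AJ)=\tau(AQ)$.

\subsection{Resolvent identities}
Put $\psi=G\delta_0$. Since $H$ is real, $G(x,y)=G(y,x)$ and $G^*\delta_0=\bar\psi$. Also
\begin{equation}\label{ward}
\eta\|\psi\|^2=\Im g,\qquad\int_\R\Im g\,dE=\pi,\qquad |\{E:|g|>K\}|\le C/K.
\end{equation}
The last bound is the weak type estimate for Borel transforms of probability measures \cite{loomis}, and $C$ is absolute.

The Cayley transform $U=(H-\bar z)(H-z)^{-1}=1+2i\eta G$ is unitary. It satisfies $U^{-1}=1-2i\eta G^*$ and $UG^*=G$. Define the self-adjoint covariant operators
\[
D=G^*JG,\qquad B=G^*JG-GJG^*=D-UDU^{-1}.
\]
From $[D,U]=BU$ and $[D,U^{-1}]=-U^{-1}B$ we get
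\begin{equation}\label{comm}
[D,G]=\frac{BU}{2i\eta},\qquad[D,G^*]=\frac{U^{-1}B}{2i\eta}.
\end{equation}
Write $\mathbf y=D\delta_0$. Since $X\delta_0=0$ and $[X,G]=-iGJG$, we have $X\psi=-iGJ\psi$. The entries of $J$ are imaginary, so $\bar{\mathbf y}=-GJG^*\delta_0$. Hence
\begin{equation}\label{y}
\mathbf y=iU^{-1}X\psi,\qquad 2\Re\mathbf y=B\delta_0,\qquad w=\eta^3\|\mathbf y\|^2\le4\Im g.
\end{equation}

\begin{Lemma}\label{int}
We have
\begin{equation}\label{mb}
m(\eta)=\int\frac{4\eta^2}{\xi^2+4\eta^2}\,d\nu\le2,\qquad b(\eta)=\int\frac{8\eta^2\xi^2}{(\xi^2+4\eta^2)^2}\,d\nu\le1.
\end{equation}
Moreover, for $K\ge2$ and an absolute constant $C$,
\begin{equation}\label{Bint}
\I\big[\eta^3\|B\delta_0\|^2\big]\le8\pi b,\qquad
\I\big[\eta^3\|\mathbf 1_{\{|H-z|>K\eta\}}\mathbf y\|^2\big]\le C(b+K^{-3}m).
\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{sigma}, $\E\|\mathbf y\|^2=\iint|s-z|^{-2}|s'-z|^{-2}d\sigma$. Convolving two Poisson kernels gives
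\begin{equation}\label{pois}
\int_\R\frac{\eta^3\,dE}{|s-z|^2|s'-z|^2}=\frac{2\pi\eta^2}{\xi^2+4\eta^2}.
\end{equation}
This proves the formula for $m$. The one for $b$ follows by differentiation.

The function in \eqref{sigma} that corresponds to $B$ has modulus $2\eta|\xi|\,|s-z|^{-2}|s'-z|^{-2}$. The larger of $|s-z|^2$ and $|s'-z|^2$ is at least $(\xi^2+4\eta^2)/4$, so
\[
\int_\R\frac{dE}{|s-z|^4|s'-z|^4}\le\frac{16\pi}{\eta^3(\xi^2+4\eta^2)^2}.
\]
This gives the first bound in \eqref{Bint}.

For the second, the integral \eqref{pois} is restricted to $|s-z|>K\eta$. If $|\xi|\ge\eta$, the full integral is at most a constant times the integrand of $b$. If $|\xi|<\eta$, then $|s'-z|\ge|s-z|/2$ on the restricted range. The restricted integral is then at most $CK^{-3}$, while the integrand of $m$ is at least $4/5$.
\end{proof}

By dominated convergence, $b(\eta)\to0$ and $m(\eta)\to\nu(\{0\})$ as $\eta\to0$. Comparing \eqref{heis} with \eqref{mb},
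\begin{equation}\label{Mm}
\E\|Xe^{-itH}\delta_0\|^2\le2t^2m(1/t).
\end{equation}

\subsection{Rank-one formulas}
Let $v=V(0)$. Let $G^\circ$ be the resolvent at $z$ of the restriction of $H$ to $\Z^d\setminus\{0\}$, extended by zero. Put $\varphi=\delta_0-\sum_{|y|=1}G^\circ\delta_y$. The Schur complement formula gives
\begin{equation}\label{schur}
g=\frac1{v-\Sigma},\qquad\psi=g\varphi,\qquad G(x,y)=G^\circ(x,y)+g\,\varphi(x)\varphi(y).
\end{equation}
Here $\Im\Sigma=\eta\|\varphi\|^2>0$, and $G^\circ$, $\varphi$, $\Sigma$ do not depend on $v$. The same formulas hold at any other site. Since $2(\Im u)^2=|u|^2-\Re u^2$ for $u\in\C$, the definition \eqref{defk} can be rewritten as
\begin{equation}\label{kmin}
\kappa\,\E_0|g|^2=2\min_{\theta\in\R}\E_0\big(\Im(e^{i\theta}g)\big)^2 .
\end{equation}

\section{Kotani theory without cocycles. Proof of Theorem \ref{refl}}\label{seckot}

\subsection{Dependence on one site}

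\begin{Lemma}\label{one}
There are $\zeta\in\ell^2(\Z^d)$ and $a\in\R$, independent of $v$, such that
\begin{equation}\label{dec}
\mathbf y=ig\zeta+2ia\Re\psi,\qquad |a|\,\|\psi\|\le\|\mathbf y\|.
\end{equation}
Moreover,
\begin{equation}\label{phase}
2\kappa\,\E_0\|g\zeta\|^2\le\E_0\|B\delta_0\|^2 .
\end{equation}
\end{Lemma}

\begin{proof}
Let $a=\langle\varphi,X\varphi\rangle/\|\varphi\|^2$. It is real, and $|a|\,\|\psi\|\le\|X\psi\|=\|\mathbf y\|$. By \eqref{schur}, $G^*=(G^\circ)^*+\bar g\,\bar\varphi\,\langle\varphi,\cdot\rangle$. Therefore
\[
U^{-1}X\psi=g\big(1-2i\eta(G^\circ)^*\big)X\varphi-2i\eta|g|^2\|\varphi\|^2a\,\bar\varphi .
\]
By \eqref{ward}, $2i\eta|g|^2\|\varphi\|^2=g-\bar g$. Setting
\[
\zeta=\big(1-2i\eta(G^\circ)^*\big)X\varphi-a(\varphi+\bar\varphi),
\]
we obtain $U^{-1}X\psi=g\zeta+a(\psi+\bar\psi)$. Together with \eqref{y} this proves \eqref{dec}.

Taking real parts in \eqref{dec} gives $B\delta_0=-2\Im(g\zeta)$. For each $x$ the number $\zeta(x)$ does not depend on $v$, so \eqref{kmin} gives
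\[
2\,\E_0\big(\Im(g\zeta(x))\big)^2\ge\kappa\,|\zeta(x)|^2\,\E_0|g|^2 .
\]
Summing over $x$ proves \eqref{phase}.
\end{proof}

\subsection{The remaining direction}
Let $f=\eta^2G^*G$, so that $0\le f\le1$.

\begin{Lemma}\label{rem}
There is a random variable $\beta\ge0$ with $\E\beta^2\le\frac94\|B\|_2^2$ such that
\[
\langle\mathbf y,f\mathbf y\rangle\le\|\mathbf y\|\,\big(\|g\zeta\|+\beta\big).
\]
\end{Lemma}

\begin{proof}
Let $h=\frac12f(G+G^*)$. It is self-adjoint and $f\Re\psi=h\delta_0$. Pair \eqref{dec} with $f\mathbf y$ and take real parts:
\[
\langle\mathbf y,f\mathbf y\rangle=\Re\langle f\mathbf y,ig\zeta\rangle-2a\Im\langle\delta_0,Dh\,\delta_0\rangle .
\]
As $D$ and $h$ are self-adjoint, $2i\Im\langle\delta_0,Dh\,\delta_0\rangle=\langle\delta_0,[D,h]\delta_0\rangle$. In view of $|a|\,\|\psi\|\le\|\mathbf y\|$, it suffices to prove
\begin{equation}\label{diag}
|\langle\delta_0,[D,h]\delta_0\rangle|\le\|\psi\|\,\beta .
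\end{equation}
The operator $h$ is the average of two products $\eta^2G_1G_2G_3$ with $G_j\in\{G,G^*\}$. For each of them,
\[
[D,G_1G_2G_3]=[D,G_1]G_2G_3+G_1[D,G_2]G_3+G_1G_2[D,G_3].
\]
We have $\|G_j\delta_0\|=\|G_j^*\delta_0\|=\|\psi\|$. So the $(0,0)$ entries of the three terms are bounded by $\|\psi\|\,\|T\delta_0\|$, where $T$ is respectively
\[
([D,G_1]G_2)^*,\qquad[D,G_2]G_3,\qquad G_2[D,G_3].
\]
By \eqref{hs} and \eqref{comm}, each of these covariant operators has $\|T\|_2\le\|B\|_2/(2\eta^2)$. Thus \eqref{diag} holds with $\beta$ equal to $\eta^2/2$ times the sum of the six norms $\|T\delta_0\|$.
\end{proof}

\subsection{Proof of Theorem \ref{refl}}
Let $K\ge2$. Since $f\ge K^{-2}$ on the spectral subspace $\{|H-z|\le K\eta\}$,
\begin{equation}\label{split}
\|\mathbf y\|^2\le K^2\langle\mathbf y,f\mathbf y\rangle+\|\mathbf 1_{\{|H-z|>K\eta\}}\mathbf y\|^2 .
\end{equation}
The event $\{\kappa\ge\kappa_0\}$ does not depend on $v$. Hence \eqref{phase} and \eqref{Bint} give
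\[
\I\big[\eta^3\|g\zeta\|^2;\kappa\ge\kappa_0\big]\le Cb/\kappa_0,\qquad\I[\eta^3\beta^2]\le Cb .
\]
Multiply \eqref{split} by $\eta^3$ and integrate over $\{\kappa\ge\kappa_0\}$. By Lemma \ref{rem}, the Cauchy--Schwarz inequality and \eqref{Bint},
\[
\I[w;\kappa\ge\kappa_0]\le C\Big(K^2\sqrt{mb/\kappa_0}+b+K^{-3}m\Big).
\]
Put $\varepsilon=b/(\kappa_0m)$. If $0<\varepsilon\le2^{-10}$, choose $K=\varepsilon^{-1/10}$. The right side is then at most $Cm\varepsilon^{3/10}$, as claimed. If $\varepsilon=0$, let $K\to\infty$. If $\varepsilon>2^{-10}$, the claim follows from $\I[w]=\pi m/2$. \qed

\section{A Landauer bound. Proof of Theorem \ref{ac}}\label{secflux}

\subsection{Current through a hyperplane}

\begin{Proposition}\label{flux}
Let $A$ be a self-adjoint covariant operator, and let $\mathcal S=\mathcal S(V)\subset\Z^d$ be a random set that is translated along with $V$. Then
\[
\eta\,|\tau(AD)|\le2\|A\|\,\P(0\in\mathcal S)+2\Big(\E\big[\eta\|AG^*\delta_0\|^2;\,0\notin\mathcal S\big]\Big)^{1/2}(\E\Im g)^{1/2}.
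\]
\end{Proposition}

\begin{proof}
Consider the bounded families that are covariant only under translations parallel to the hyperplane $\{x_1=0\}$. They form a von Neumann algebra with the normal semifinite trace
\[
\Tr F=\E\sum_{n\in\Z}F(ne,ne).
\]
We use three standard properties of such traces \cite[Chapter V]{tak}. The trace is cyclic when one factor is integrable. One has $|\Tr(FT)|\le\|F\|\Tr|T|$. The projections onto the closed ranges of $T$ and $T^*$ have equal traces.

Let $\chi$ be the indicator function of $\{x_1\ge1\}$. Then $J_0=i[H,\chi]$ is the part of $J$ on the bonds $(x,x+e)$ with $x_1=0$. Split it as $J_0=J'+J''$, where $J'$ consists of the bonds with both ends outside $\mathcal S$. For $F$ in our algebra,
\begin{equation}\label{trJ}
\begin{split}
\Tr(FJ_0)&=i\,\E\big[F(e,0)-F(0,e)\big],\\
\Tr(FJ')&=i\,\E\big[F(e,0)-F(0,e);\ 0,e\notin\mathcal S\big].
\end{split}
\end{equation}
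If $F$ is fully covariant, the first expression equals $\tau(FJ)$. Taking $F=GAG^*$, we get
\[
2\eta\,\tau(AD)=\Tr(AT),\qquad T:=2\eta\,G^*J_0G .
\]
The identity $[\chi,G]=-iGJ_0G$ shows that $T=U^{-1}\chi U-\chi$. This is a difference of two orthogonal projections, so $\|T\|\le1$.

Let $P$ be the projection onto the closed range of $G^*J''$. Its trace is at most that of the projection onto the sites touched by $J''$. Hence $\Tr P\le4\P(0\in\mathcal S)$, and
\[
|\Tr(APT)|\le4\|A\|\,\P(0\in\mathcal S).
\]
On the other hand, $(1-P)T=2\eta(1-P)G^*J'G$. Therefore
\[
\Tr\big(A(1-P)T\big)=2\eta\Tr(FJ'),\qquad F=GA(1-P)G^* .
\]
The entries of this $F$ satisfy $|F(x,y)|\le\|AG^*\delta_x\|\,\|G^*\delta_y\|$. By \eqref{trJ}, the Cauchy--Schwarz inequality, stationarity and \eqref{ward},
\[
|\Tr(A(1-P)T)|\le4\Big(\E\big[\eta\|AG^*\delta_0\|^2;\,0\notin\mathcal S\big]\Big)^{1/2}(\E\Im g)^{1/2}.
\]
Adding the two bounds completes the proof.
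\end{proof}

\begin{Corollary}\label{trunc}
There is an absolute constant $C$ such that, for all $K,\eta>0$,
\[
m\le \frac CK+C\big(\I[w;|g|\le K]+b\big)^{1/2}.
\]
\end{Corollary}

\begin{proof}
Take $A=\eta^2D$ and $\mathcal S=\{x:|G(x,x)|>K\}$. Then $\|A\|\le2$ and $\eta\,\tau(AD)=\E w$. By \eqref{comm},
\[
\eta\|DG^*\delta_0\|\le\|\mathbf y\|+\tfrac12\|B\delta_0\|,\qquad\text{so}\qquad
\eta\|AG^*\delta_0\|^2\le2w+\tfrac12\eta^3\|B\delta_0\|^2 .
\]
Integrate Proposition \ref{flux} over $E$, and use the Cauchy--Schwarz inequality, \eqref{ward} and \eqref{Bint}.
\end{proof}

We will also use that $\pi^{-1}\E\Im g$ is the Poisson integral of a fixed probability measure, the density of states. Consequently
\begin{equation}\label{tight}
\lim_{R\to\infty}\ \sup_{0<\eta\le1}\I[\Im g;|E|>R]=0 .
\end{equation}

\subsection{Proof of Theorem \ref{ac}}
Let $P_s$ be the projection onto the singular subspace of $H$. It is covariant. For each $V$ it is a spectral projection of $H$, so it commutes with $Q$. Put $A=QP_s$. Since $A$ commutes with $H$ and $\int\eta\,G^*G\,dE=\pi$,
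\[
\int_\R\eta\,\tau(AD)\,dE=\pi\tau(AJ)=\pi\tau(AQ)=\pi\|QP_s\|_2^2 .
\]
Let $p=\eta\|AG^*\delta_0\|^2\le4\Im g$. Up to the factor $\pi$, this is the Poisson integral of the spectral measure of $A\delta_0$, which is singular. By Fatou's theorem, $p\to0$ as $\eta\to0$ for Lebesgue almost every $E$. Bounded convergence and \eqref{tight} give $\I[\min(1,p)]\to0$.

Apply Proposition \ref{flux} with $\mathcal S=\{x:\eta\|AG^*\delta_x\|^2>1\}$ and integrate over $E$:
\[
\|QP_s\|_2^2\le C\,\I[\min(1,p)]+C\,\I[\min(1,p)]^{1/2}\longrightarrow0 .
\]
Thus $QP_s\delta_0=0$ almost surely, and by covariance $QP_s=0$. \qed

\section{Proofs of Theorems \ref{main3} and \ref{main1}}\label{sec13}

\subsection{Proof of Theorem \ref{main3}}
By \eqref{Mm} we must show that $m(\eta)\to0$. By Corollary \ref{trunc} and $b(\eta)\to0$, it suffices to show that $\I[w;|g|\le K]\to0$ for each fixed $K$.

Fix $\varepsilon>0$. By \eqref{tight}, choose $R$ with $\I[\Im g;|E|>R]<\varepsilon$ for all $\eta\le1$. Then choose $\delta$ and $L$ with
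\[
2R\delta<\varepsilon,\qquad2RK\,\P(|v|>L)<\varepsilon .
\]
If $\Im g\ge\delta$, $|g|\le K$ and $|v|\le L$, then $\Sigma=v-1/g$ belongs to the compact set
\[
\mathcal K=\{\Sigma:\ \Im\Sigma\ge\delta/K^2,\ |\Sigma|\le L+1/\delta\}.
\]

For a fixed conditional law of $v$, formula \eqref{defk} defines a continuous function $\kappa(\Sigma)$ on the upper half-plane. The argument of $1/(v-\Sigma)$ lies in $(0,\pi)$ and is strictly monotone in $v$. So $\kappa(\Sigma)>0$ unless the law is a point mass. Hence $\kappa_*=\min_{\mathcal K}\kappa$ is an almost surely positive random variable that does not depend on $z$. Choose $\kappa_0\in(0,1]$ with $2RK\,\P(\kappa_*<\kappa_0)<\varepsilon$.

Recall that $w\le4\Im g\le4K$ on $\{|g|\le K\}$. Each of the four events
\[
|E|>R,\qquad|E|\le R,\ \Im g<\delta,\qquad|E|\le R,\ |v|>L,\qquad|E|\le R,\ \kappa_*<\kappa_0
\]
therefore contributes at most $4\varepsilon$ to $\I[w;|g|\le K]$. Outside these events $\kappa\ge\kappa_0$. By Theorem \ref{refl},
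\[
\I[w;|g|\le K]\le16\varepsilon+C\big(b(\eta)/\kappa_0\big)^{3/10}.
\]
Let $\eta\to0$, and then $\varepsilon\to0$. \qed

\subsection{Proof of Theorem \ref{main1}}
The first assertion is a special case of Theorem \ref{main3}. Assume now that the law of $v$ is bounded. Constants may depend on the law and on $d$.

\begin{Lemma}\label{kb}
We have $\kappa\ge c\,(\Im\Sigma)^4(1+|\Sigma|)^{-6}$.
\end{Lemma}

\begin{proof}
Write $\Sigma=p+iq$. Then
\[
\Im(e^{i\theta}g)=\frac{(v-p)\sin\theta+q\cos\theta}{|v-\Sigma|^2}.
\]
The mean square of the numerator is a quadratic form in $(\sin\theta,\cos\theta)$. Its determinant is $q^2\operatorname{Var}(v)$ and its trace is at most $C(1+|\Sigma|)^2$. Its minimum on the unit circle is thus at least $cq^2(1+|\Sigma|)^{-2}$. Now use $|v-\Sigma|\le C(1+|\Sigma|)$ and $\E_0|g|^2\le q^{-2}$ in \eqref{kmin}.
\end{proof}

Let $\delta,\eta\in(0,1]$. If $\Im g\ge\delta$ and $|g|\le1/\delta$, then $\Im\Sigma=\Im g/|g|^2\ge\delta^3$ and $|\Sigma|\le C/\delta$. Lemma \ref{kb} then gives $\kappa\ge c\delta^{18}$.

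The spectrum of $H$ lies in a fixed interval $[-R,R]$, and $\Im g\le(|E|-R)^{-2}$ for $|E|>R$. Hence $\I[w;\Im g<\delta]\le C\delta^{1/2}$. By Theorem \ref{refl},
\[
\I[w;|g|\le1/\delta]\le C\delta^{1/2}+C\delta^{-6}b^{3/10}.
\]
Corollary \ref{trunc} with $K=1/\delta$ and $b\le1$ now give
\[
m\le C\big(\delta^{1/4}+\delta^{-3}b^{3/20}\big).
\]
Choose $\delta=b^{1/25}$, or let $\delta\to0$ if $b=0$. We obtain $m\le Cb^{1/100}$, that is,
\[
\eta\,m'(\eta)\ge c\,m(\eta)^{100},\qquad0<\eta\le1 .
\]
So $m^{-99}$ grows at least linearly in $\log(1/\eta)$, and $m(\eta)\le C(\log(1/\eta))^{-1/99}$. The theorem follows from \eqref{Mm}. \qed

\section{A power saving. Proof of Theorem \ref{main2}}\label{sec2}

In this section $V$ is i.i.d.\ with a density satisfying \eqref{rho}, and $0<\eta\le1$. By \eqref{schur},
\begin{equation}\label{wegner}
\E_0\Im g=\Im\Sigma\cdot\E_0|g|^2\le\pi\|\rho\|_\infty .
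\end{equation}
Lemma \ref{large} in the Appendix provides $R$ such that $\I[w;|E|>R]\le C\eta$. We fix this $R$ and consider $|E|\le R$. Constants may depend on $\rho$ and $d$, but not on $z$.

\subsection{Bounded self-energies scatter}

\begin{Lemma}\label{kp}
For every $L$ there is $\kappa_0>0$ such that $\kappa\ge\kappa_0$ whenever $|\Sigma|\le L$.
\end{Lemma}

\begin{proof}
Write $\Sigma=p+iq$. Restrict the expectation in \eqref{kmin} to $v=p+qs$ with $|s|\le1$. There $|v|\le2L$, so $\rho(v)\ge c_L>0$. Hence
\[
\kappa\,\E_0|g|^2\ge\frac{2c_L}q\min_\theta\int_{-1}^1\Big(\Im\frac{e^{i\theta}}{s-i}\Big)^2ds=\frac{c_L'}q,\qquad c_L'>0 .
\]
By \eqref{wegner}, $\E_0|g|^2\le\pi\|\rho\|_\infty/q$.
\end{proof}

\subsection{Large self-energies carry little weight}
Let $\mathcal N=\{y\in\Z^d:|y|\le1\}$.

\begin{Lemma}\label{nb}
For $y\in\mathcal N$ and $|E|\le R$,
\[
\eta^3\,\E\big[(1+V(y)^2)\|XG\delta_y\|^2\big]\le C(\E w+\eta^2).
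\]
\end{Lemma}

\begin{proof}
Write $X=(X-y_1)+y_1$. Stationarity, \eqref{ward} and \eqref{wegner} give $\eta^3\E\|XG\delta_y\|^2\le C(\E w+\eta^2)$ for all $|y|\le2$. Now apply $X$ to the identity
\[
V(y)G\delta_y=\delta_y+zG\delta_y-\sum_{|y'-y|=1}G\delta_{y'} . \qedhere
\]
\end{proof}

\begin{Lemma}\label{small}
For $\delta>0$ and $|E|\le R$, we have $\E[w;|g|<\delta]\le C\delta\,(\E w+\eta^2)$.
\end{Lemma}

\begin{proof}
Put
\[
\Theta=\sum_{y\in\mathcal N}(1+V(y)^2)\,|G(y,0)|^2 .
\]
The equation $\sum_{|y|=1}G(y,0)+(v-z)g=1$ shows that $\Theta\ge c>0$.

Fix $y\in\mathcal N$ and all values of the potential except $V(y)$. By \eqref{schur} at the site $y$, the function $V(y)\mapsto g$ is either constant or traverses a circle at most once. Its derivative is $-G(y,0)^2$. The part of a circle inside a disc of radius $\delta$ has length at most $2\pi\delta$. Therefore
\[
\int_\R|G(y,0)|^2\,\mathbf 1_{\{|g|<\delta\}}\,dV(y)\le2\pi\delta .
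\]
Since $(1+v^2)\rho(v)$ is bounded, it follows that
\begin{equation}\label{arc}
\E\big[\Theta\,\mathbf 1_{\{|g|<\delta\}}\ \big|\ (V(x))_{x\notin\mathcal N}\big]\le C\delta .
\end{equation}

Let $\widetilde V$ be obtained from $V$ by resampling the values on $\mathcal N$ independently, and let $\widetilde G$ be its resolvent. Then
\[
G\delta_0=\widetilde G\delta_0+\sum_{y\in\mathcal N}\big(\widetilde V(y)-V(y)\big)G(y,0)\,\widetilde G\delta_y .
\]
Applying $X$ and using $\Theta\ge c$, we get
\[
\|XG\delta_0\|^2\le C\,\Theta\sum_{y\in\mathcal N}(1+\widetilde V(y)^2)\|X\widetilde G\delta_y\|^2 .
\]
Given the potential outside $\mathcal N$, the last sum is independent of $\Theta\,\mathbf 1_{\{|g|<\delta\}}$. Moreover $\widetilde V$ has the same law as $V$. The lemma now follows from \eqref{arc} and Lemma \ref{nb}.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
Lemma \ref{nb} with $y=0$ gives $\E[w;|v|>L]\le CL^{-2}(\E w+\eta^2)$. Note that $\E w<\infty$ by \eqref{y}. Using also Lemma \ref{small}, we can fix $\delta$ small and $L$ large so that
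\[
\E w\le2\,\E\big[w;\ |g|\ge\delta,\ |v|\le L\big]+\eta^2,\qquad|E|\le R .
\]
On this event $|\Sigma|\le L+1/\delta$, so $\kappa\ge\kappa_0$ by Lemma \ref{kp}. Integrate over $|E|\le R$, add the large energies, and apply Theorem \ref{refl}:
\[
m\le C\,m^{7/10}b^{3/10}+C\eta .
\]
By Young's inequality there is $c\in(0,\frac12]$ with
\[
c\,m(\eta)\le\eta\,m'(\eta)+\eta,\qquad0<\eta\le1 .
\]
Equivalently, $(\eta^{-c}m)'\ge-\eta^{-c}$. Integrating from $\eta$ to $1$ and using $m(1)\le2$ gives $m(\eta)\le4\eta^c$. The bound on $M(t)$ follows from \eqref{Mm}.

For the almost sure statement, let $r(t)=\|Xe^{-itH}\delta_0\|$. By \eqref{heis} it is a $2$-Lipschitz function of $t$. Take $t_n=n^k$ with $k>2/c$. Then
\[
\P\big(r(t_n)>t_n^{1-c/4}\big)\le Ct_n^{-c/2},
\]
which is summable. Since $t_{n+1}-t_n\le Ct_n^{1-1/k}$, the Borel--Cantelli lemma gives $r(t)=O(t^{1-c/4}+t^{1-1/k})$ almost surely. \qed

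\section{Appendix}

The following is the large-energy argument of Aizenman and Molchanov \cite{am}, with a passage to second moments in the spirit of Graf \cite{graf}. We include it in the form needed above.

\begin{Lemma}\label{large}
Under \eqref{rho} there are $R,C$ such that $\I[w;|E|>R]\le C\eta$ for $0<\eta\le1$.
\end{Lemma}

\begin{proof}
For every $\Sigma'\in\C$ and $|E|\ge2$, assumption \eqref{rho} gives
\[
\int\frac{\rho(v)\,dv}{|v-\Sigma'|^{1/2}}\le\frac C{(1+|\Sigma'|)^{1/2}},\qquad
\int\frac{|v-z|^{1/2}\rho(v)\,dv}{|v-\Sigma'|^{1/2}}\ge\frac{c\,|E|^{1/2}}{(1+|\Sigma'|)^{1/2}} .
\]
For the first bound, treat $|v-\Sigma'|<|\Sigma'|/2$ separately. For the second, restrict to $|v|\le1$.

Fix $x\ne0$ and put $F(y)=\E|G^\circ(x,y)|^{1/2}$, so that $F$ is bounded and $F(0)=0$. As a function of $V(y)$, the entry $G^\circ(x,y)$ is a multiple of $(V(y)-\Sigma')^{-1}$ for some $\Sigma'$. For $y=x$ the multiple is $1$, so $F(x)\le C$. For $y\ne x,0$ we have
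\[
(V(y)-z)G^\circ(x,y)=-\sum_{|y'-y|=1}G^\circ(x,y'),
\]
and the two bounds above give $F(y)\le C|E|^{-1/2}\sum_{|y'-y|=1}F(y')$. If $|E|>R$ with $R$ large, then $F(y)\le\frac12\max_{|y'-y|=1}F(y')$. It follows that $\sup F=F(x)$ and, by iteration, that $F(y)\le C2^{-|x-y|}$. Hence $\E|\varphi(x)|^{1/2}\le C2^{-|x|}$.

Since $\|\varphi\|\ge|\varphi(0)|=1$, we have $|\varphi(x)|^2/\|\varphi\|^2\le\min(1,|\varphi(x)|^2)\le|\varphi(x)|^{1/2}$. Thus
\[
w=\eta^2\Im g\sum_xx_1^2\,\frac{|\varphi(x)|^2}{\|\varphi\|^2}\le\eta^2\Im g\sum_xx_1^2\,|\varphi(x)|^{1/2}.
\]
As $\varphi$ does not depend on $v$, \eqref{wegner} gives $\E w\le C\eta^2$ for $|E|>R$. So the range $R<|E|\le1/\eta$ contributes at most $C\eta$.

Finally, for $L\ge\frac12$,
\[
\E\|\mathbf 1_{\{|H|>L\}}\delta_0\|^2\le\E\min\big(1,(v^2+2d)/L^2\big)\le C/L .
\]
Taking $L=1/(2\eta)$ and using the decay of the Poisson kernel, we get $\I[\Im g;|E|>1/\eta]\le C\eta$. Since $w\le4\Im g$, the proof is complete.
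\end{proof}

\begin{thebibliography}{99}

\bibitem{am} M. Aizenman and S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, Comm. Math. Phys. 157 (1993).

\bibitem{aw} M. Aizenman and S. Warzel, Absolutely continuous spectrum implies ballistic transport for quantum particles in a random potential on tree graphs, J. Math. Phys. 53 (2012).

\bibitem{anderson} P. W. Anderson, Absence of diffusion in certain random lattices, Phys. Rev. 109 (1958).

\bibitem{ak} J. Asch and A. Knauf, Motion in periodic potentials, Nonlinearity 11 (1998).

\bibitem{bes} J. Bellissard, A. van Elst and H. Schulz-Baldes, The noncommutative geometry of the quantum Hall effect, J. Math. Phys. 35 (1994).

\bibitem{bdh} A. Black, R. Drogin and F. Hern\'andez, Self-consistent equations and quantum diffusion for the Anderson model, preprint (2025).

\bibitem{brs} J. Breuer, E. Ryckman and B. Simon, Equality of the spectral and dynamical definitions of reflection, Comm. Math. Phys. 295 (2010).

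\bibitem{bjlp} L. Bruneau, V. Jak\v si\'c, Y. Last and C.-A. Pillet, Conductance and absolutely continuous spectrum of 1D samples, Comm. Math. Phys. 344 (2016).

\bibitem{ckm} R. Carmona, A. Klein and F. Martinelli, Anderson localization for Bernoulli and other singular potentials, Comm. Math. Phys. 108 (1987).

\bibitem{esy} L. Erd\H os, M. Salmhofer and H.-T. Yau, Quantum diffusion for the Anderson model in the scaling limit, Ann. Henri Poincar\'e 8 (2007).

\bibitem{fs} J. Fr\"ohlich and T. Spencer, Absence of diffusion in the Anderson tight binding model for large disorder or low energy, Comm. Math. Phys. 88 (1983).

\bibitem{gj} L. Ge and S. Jitomirskaya, Intrinsic symplectic structure and sharp arithmetic universality, arXiv:2407.08866.

\bibitem{gjy} L. Ge, S. Jitomirskaya and J. You, Kotani theory, Puig's argument, and stability of The Ten Martini Problem, arXiv:2308.09321.

\bibitem{gjy2} L. Ge, S. Jitomirskaya and J. You, The Robust Ten Martini Problem, arXiv:2609.15812.

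\bibitem{graf} G. M. Graf, Anderson localization and the space-time characteristic of continuum states, J. Stat. Phys. 75 (1994).

\bibitem{jl1} V. Jak\v si\'c and Y. Last, Spectral structure of Anderson type Hamiltonians, Invent. Math. 141 (2000).

\bibitem{jl2} V. Jak\v si\'c and Y. Last, Simplicity of singular spectrum in Anderson-type Hamiltonians, Duke Math. J. 133 (2006).

\bibitem{kang} Y. Kang and J. Schenker, Diffusion of wave packets in a Markov random potential, J. Stat. Phys. 134 (2009).

\bibitem{klein} A. Klein, Spreading of wave packets in the Anderson model on the Bethe lattice, Comm. Math. Phys. 177 (1996).

\bibitem{km} A. Klein and P. M\"uller, The conductivity measure for the Anderson model, J. Math. Phys. Anal. Geom. 4 (2008).

\bibitem{kot} S. Kotani, Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators, in Stochastic Analysis (Katata/Kyoto, 1982), North-Holland, 1984.

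\bibitem{ks} S. Kotani and B. Simon, Stochastic Schr\"odinger operators and Jacobi matrices on the strip, Comm. Math. Phys. 119 (1988).

\bibitem{last} Y. Last, Quantum dynamics and decompositions of singular continuous spectra, J. Funct. Anal. 142 (1996).

\bibitem{lwyz} X. Li, Z. Wang, J. You and Q. Zhou, Transfer operators, canonical center dynamics, and spectral applications for long-range operators, arXiv:2606.29154.

\bibitem{loomis} L. H. Loomis, A note on the Hilbert transform, Bull. Amer. Math. Soc. 52 (1946).

\bibitem{sim83} B. Simon, Kotani theory for one dimensional stochastic Jacobi matrices, Comm. Math. Phys. 89 (1983).

\bibitem{sim90} B. Simon, Absence of ballistic motion, Comm. Math. Phys. 134 (1990).

\bibitem{sim00} B. Simon, Schr\"odinger operators in the twenty-first century, in Mathematical Physics 2000, Imperial College Press, 2000.

\bibitem{sw} B. Simon and T. Wolff, Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians, Comm. Pure Appl. Math. 39 (1986).

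\bibitem{tak} M. Takesaki, Theory of Operator Algebras I, Springer, 1979.

\end{thebibliography}

\end{document}
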